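\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem*{conventions}{Conventions}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\ch}{ch}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}

\begin{document}
\title{Bott periodicity and non-linear circle actions on $\CP^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
For every $n\ge 8$ we construct infinitely many pairwise non-conjugate Hamiltonian circle actions on the standard $\CP^n$ which are not conjugate into $PU(n+1)$. The same construction shows, for $n\ge 6$, that $\Ham(\CP^n)$ has infinite dimensional mod $7$ homology, and that every sublevel set of the Hofer length functional has non-trivial homology. These results come from a two-sphere of equivariant symplectomorphisms of a ball, which is built from a lens space and detected by Bott periodicity.
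\end{abstract}
\maketitle

\section{Introduction}
This paper compares the Hamiltonian group $\Ham(\CP^n)$ of the Fubini--Study form with its subgroup $PU(n+1)$. For $n\le2$ the inclusion is a homotopy equivalence, by theorems of Smale and Gromov \cite{Gromov}, and every Hamiltonian circle action is conjugate to a linear one \cite{Karshon}.

For larger $n$ it is known that the linear group survives in the Hamiltonian group. Reznikov \cite{Reznikov} proved this for rational homotopy. Savelyev \cite{Bott} used Bott periodicity to identify quantum characteristic classes with Chern classes in a stable range. He deduced that the cycles in $\Omega SU(n+1)$ which belong to circle subgroups in this range cannot be shortened for the positive Hofer length. Chow \cite{Chow} obtained results of this kind for coadjoint orbits. Here we go in the opposite direction, and show that in high dimensions the linear group accounts neither for the circle subgroups of $\Ham(\CP^n)$ nor for its topology.

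\subsection{Outline}
A circle action on $\CP^n$ is \emph{linear} if it is given by a homomorphism to $PU(n+1)$. Our main result is the following.

\begin{theorem}\label{thm.circle}
Let $n\ge8$. There are Hamiltonian circle actions $\alpha_0,\alpha_1,\alpha_2,\ldots$ on the standard symplectic $\CP^n$ with these properties.
\begin{enumerate}
\item The action $\alpha_0$ is linear and has isolated fixed points. Each $\alpha_k$ agrees with $\alpha_0$ outside a small neighborhood of one non-constant orbit.
\item No two of the $\alpha_k$ are conjugate by a symplectomorphism.
\item For $k\ge1$, the action $\alpha_k$ is not conjugate by a symplectomorphism to any linear action.
\end{enumerate}
\end{theorem}

Thus the fixed point data do not determine a Hamiltonian circle action, even on $\CP^n$. This is in contrast with the uniqueness theorems in dimension four \cite{Karshon} and for certain actions in dimension six \cite{Gonzalez,McDuff}. By Delzant's theorem \cite{Delzant}, $\alpha_k$ does not extend to a toric action for $k\ge1$. Hence $\Ham(\CP^n)$ has maximal tori of dimension less than $n$. Exotic \emph{smooth} circle actions on projective spaces go back to Petrie \cite{Petrie}. We know of no earlier Hamiltonian examples.

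The construction also applies to the homotopy type.

\begin{theorem}\label{thm.infinite}
Let $n\ge6$.
\begin{enumerate}
\item The cokernel of $\pi_jPU(n+1)\to\pi_j\Ham(\CP^n)$ is non-zero for infinitely many $j$.
\item The homology $H_*(\Ham(\CP^n);\F_7)$ is infinite dimensional. In particular $\Ham(\CP^n)$ is not homotopy equivalent to a finite complex or to a finite dimensional Lie group.
\end{enumerate}
\end{theorem}

The argument runs as follows. Let $\Z/7$ act on $\C^3=\R^6$ with weights $1,2,4$. Because of the identity
\begin{equation}\label{eq.ewing}
\csc\theta+\csc2\theta+\csc4\theta=0,\qquad \theta\in\tfrac{2\pi}{7}\Z\setminus2\pi\Z,
\end{equation}
there is a loop of compactly supported equivariant diffeomorphisms of $\R^6$ whose derivative at the origin is a non-trivial loop of scalars. We lift this loop to $\R^6\times\R^6$ in two ways, treating each factor in turn as the base of a cotangent bundle. The commutator of the two lifts has compact support, and is the identity near the origin. Its derivative along a ray is homotopic to a Bott map, and so gives a non-zero element of $\pi_3U(6)$. On the other hand, the unitary centralizer of the group is a torus, which has no $\pi_3$. This discrepancy is what we detect: by a secondary Chern class in Theorem \ref{thm.circle}, and by homotopy fixed points in Theorem \ref{thm.infinite}.

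The role of \eqref{eq.ewing} in smooth transformation groups was found by Ewing \cite{Ewing}, see also \cite{Schultz,Wang}, and our Lemma \ref{lemma.lens} is a variant of his construction. Commutators involving cotangent lifts were used by Dimitroglou Rizell and Evans \cite{DRE}, who pair them with Dehn twists. Casals, Keating and Smith \cite{CKS} realized exotic diffeomorphisms symplectically for a non-standard form on a disc.

\subsection{Applications to Hofer geometry}
If a Hamiltonian loop is generated by $H_t$, with mean zero for each $t$, its positive Hofer length is $L^+=\int_0^1\max H_t\,dt$. Let $\Omega^E\Ham(\CP^n)$ be the set of based loops with $L^+\le E$. In the Morse theory of \cite{Bott}, the critical manifolds are conjugacy classes of circle subgroups of a unitary group. Theorem \ref{thm.circle} gives infinitely many conjugacy classes of circle subgroups of $\Ham(\CP^n)$ on a single level of $L^+$.

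Savelyev \cite[Section 1.2]{Bott} also raised the possibility that the sublevel sets have homology however small $E$ is. They do.

\begin{theorem}\label{thm.hofer}
Let $n\ge6$ and $E>0$. The path component of the constant loop in $\Omega^E\Ham(\CP^n)$ has non-zero reduced homology with $\F_7$ coefficients. So does the path component of the identity in the Hofer ball of radius $E$ in $\Ham(\CP^n)$.
\end{theorem}

Hence the strong form of the injectivity radius conjecture of Lalonde and Savelyev \cite{LS} fails for $\CP^n$, $n\ge6$. Our proofs do not locate the degrees in which the classes of Theorems \ref{thm.infinite} and \ref{thm.hofer} occur, and they do not settle the following.

\begin{question}
Is every Hamiltonian circle action on $\CP^n$ conjugate to a linear one when $3\le n\le7$? Is $PU(n+1)\to\Ham(\CP^n)$ a homotopy equivalence when $3\le n\le5$? Is it always a rational equivalence?
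\end{question}

\section{Setup}
In this section we state the two main propositions and deduce Theorem \ref{thm.circle} from them.

\begin{conventions}
Groups of diffeomorphisms carry the $C^\infty$ topology. A compact family of compactly supported maps is supported in one compact set. Families of symplectomorphisms are taken to be smooth, as they may be after an equivariant approximation. The letter $\Gamma$ denotes a cyclic group $\Z/7^r$, and it acts on groups of transformations by conjugation.
\end{conventions}

\subsection{Topological preliminaries}
For a $\Gamma$-space $Y$ let $Y^{h\Gamma}=\Map^\Gamma(E\Gamma,Y)$. Let $\widehat Y$ be the Bousfield--Kan $\F_7$-completion \cite{BK}.

\begin{theorem}[Sullivan conjecture \cite{Carlsson,Lannes}]\label{thm.sullivan}
For a finite $\Gamma$-complex $Y$, the natural map from the completion of $Y^\Gamma$ to $\widehat Y^{h\Gamma}$ is a weak equivalence.
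\end{theorem}

\begin{theorem}[Dwyer--Wilkerson {\cite[Sections 5 and 6]{DW}}]\label{thm.dw}
Let $G\supset\Gamma$ be a connected topological group with $H_*(G;\F_7)$ finite dimensional. Then $\widehat G^{h\Gamma}$, the centralizer of $\Gamma$ in the $7$-compact group $\widehat G$, is a $7$-compact group. In particular its second homotopy group is finite.
\end{theorem}

\begin{lemma}\label{lemma.multiple}
Let $Y$ be a pointed $\Gamma$-space, and let $a\in\pi_2(Y^\Gamma)$ map to zero in $\pi_2Y$.
\begin{enumerate}
\item If $Z$ is a finite dimensional free $\Gamma$-complex, a non-zero multiple of $a$ vanishes in $\pi_2\Map^\Gamma(Z,Y)$.
\item If $\pi_jY=0$ for all large $j$, a non-zero multiple of $a$ vanishes in $\pi_2(Y^{h\Gamma})$.
\end{enumerate}
\end{lemma}
\begin{proof}
By hypothesis $a$ has an equivariant null-homotopy over the $0$-skeleton of $E\Gamma$. Suppose a null-homotopy is given over the $(j-1)$-skeleton. The obstruction to extending it over the $j$-skeleton, after changing it on the $(j-1)$-cells, lies in $H^j(\Gamma;\pi_{j+2}Y)$. This obstruction is additive, and the group is killed by $|\Gamma|$. So $|\Gamma|^ja$ is null over the $j$-skeleton. This proves (1), since $Z$ maps equivariantly to some skeleton. In (2) all obstruction groups vanish from some stage on.
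\end{proof}

\subsubsection*{Pseudoisotopy}
Let $\mathcal C(Q)$ be the pseudoisotopy group of a compact connected manifold $Q$ of dimension at least $6$. There is an exact sequence
\[
Wh_1^+(\pi_1Q;\Z/2\oplus\pi_2Q)\to\pi_0\mathcal C(Q)\to Wh_2(\pi_1Q),
\]
see \cite{HW,Igusa}. If $\pi_1Q$ is finite and $\pi_2Q=0$, the first group is finite by its definition. The last is a quotient of $K_2(\Z[\pi_1Q])$, which is finite \cite{Garland,Kuku}. So in this case $\pi_0\mathcal C(Q)$ is finite.

\subsubsection*{Bott periodicity}
The \emph{degree} of a map from a compact oriented $3$-manifold to $U(d)$, equal to $1$ on the boundary, is the value of the primitive generator of $H^3(U(d);\Z)$ on it. Degrees add under pointwise multiplication. Let $P_x$, $x\in S^2$, be a family of orthogonal projections of $\C^d$, whose images form a bundle $E$. The Bott map
\begin{equation}\label{eq.bott}
S^2\times S^1\to U(d),\qquad(x,z)\mapsto zP_x+1-P_x,
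\end{equation}
has degree $c_1(E)[S^2]$, up to a universal sign.

\subsection{Equivariant families on a ball}
Let $G_m$ be the group of compactly supported symplectomorphisms of $\C^m$. For each $m\ge6$ we fix $r$ and a unitary action of $\Gamma=\Z/7^r$ on $\C^m$ as follows. On $\C^6$ the weights are $7^{r-1}j$, $1\le j\le6$. If $m=6$ we take $r=1$. If $m>6$ we take $r\ge2$ large, and let the remaining weights be distinct units modulo $7^r$. Thus \emph{the $m$ weights are distinct and non-zero}. Let $G_m'\subset G_m^\Gamma$ be the subgroup of equivariant maps which are the identity near the origin.

Consider a based family $\phi$, parametrized by $S^2$, of compactly supported diffeomorphisms of $\C^m$ which are the identity near the origin. Its derivative along a ray from the origin is a map $S^2\times[0,\infty)\to GL_{2m}(\R)$. This equals $1$ near both ends and over the base point, so it defines
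\[
\nu(\phi)\in\pi_3GL_{2m}(\R)\cong\pi_3U(m)\cong\Z.
\]
The number $\nu$ is independent of the ray, invariant under homotopies of such families, and additive. The key step is the following, which is proved in Section \ref{section.main}.

\begin{proposition}\label{prop.family}
For every $m\ge6$ there is $\phi\in\pi_2G_m'$ which maps to zero in $\pi_2G_m$ and has $\nu(\phi)\ne0$.
\end{proposition}

\subsection{Suspension}
Let $(W,\omega_W)$ be a symplectic manifold. Let $\Phi:W\to G_m$ be smooth and locally constant outside a compact set, with supports in a fixed compact set. For $\lambda>0$ put
\[
\widetilde\Phi(w,z)=(w,\lambda\Phi_w(z/\lambda)),
\]
and let $\omega$ be the product form on $W\times\C^m$.

\begin{lemma}\label{lemma.suspension}
For small $\lambda$ the forms $(1-t)\omega+t\widetilde\Phi^*\omega$, $0\le t\le1$, are symplectic. If $\Phi$ is the identity outside a compact set, then $\widetilde\Phi$ is isotopic with compact support to a symplectomorphism $S\Phi$. The isotopy is stationary on any open set where $\widetilde\Phi$ is the identity. The construction works in compact families, and is natural for symplectomorphisms of $W$ and unitary maps of $\C^m$.
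\end{lemma}
\begin{proof}
In the coordinate $z/\lambda$, and after division by $\lambda^2$, the forms become $\lambda^{-2}\omega_W+\tau_t$. Here $\tau_t$ is independent of $\lambda$, is standard on every fiber $\{w\}\times\C^m$, and is standard outside a compact set. Such a form is non-degenerate for small $\lambda$. For the rest apply Moser's argument with the primitive $\widetilde\Phi^*\beta-\beta$, where $\beta$ is the radial Liouville form of $\C^m$.
\end{proof}

\subsection{The circle actions}
Let $n\ge8$ and $m=n-2$. Put $g_1=|\Gamma|$, and let $g_2,g_3$ be distinct primes greater than $n$. Set
\[
w_0=0,\qquad w_2=g_1g_3,\qquad w_3=g_1g_2.
\]
By the Chinese remainder theorem we can choose a multiple $w_1$ of $g_2g_3$, and integers $w_4,\ldots,w_n$, such that:
\begin{itemize}
\item $w_1,w_4,\ldots,w_n$ are, modulo $g_1$, the weights of $\Gamma$ on $\C^m$;
\item $w_2,w_4,\ldots,w_n$ are distinct and non-zero modulo $g_2$;
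\item $w_3,w_4,\ldots,w_n$ are distinct and non-zero modulo $g_3$.
\end{itemize}
Let $M_0$ be $\CP^n$ with the linear action $\alpha_0$ of weights $w_0,\ldots,w_n$. The weights are distinct. So the fixed points are the coordinate points $p_0,\ldots,p_n$, and the moment map takes distinct values at them. Consider the projective planes and lines spanned by these points:
\begin{gather*}
F_1=\overline{p_0p_2p_3},\qquad F_2=\overline{p_0p_1p_3},\qquad F_3=\overline{p_0p_1p_2},\\
X=F_1\cup F_2\cup F_3,\qquad \cT=\overline{p_0p_1}\cup\overline{p_0p_2}\cup\overline{p_0p_3}.
\end{gather*}
The plane $F_j$ is the component through $p_0$ of the fixed set of $\Z/g_j\subset S^1$. This subgroup acts on the normal bundle of $F_j$ with distinct weights.

A generic orbit in $F_1$ has stabilizer $\Gamma$. By the equivariant normal form \cite{GS}, it has a neighborhood
\[
\cU=\bigl(S^1\times(-\epsilon,\epsilon)\times B\bigr)/\Gamma,
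\]
with the product symplectic form. Here $B$ is a ball in $\C\oplus\C^m$, the group $\Gamma$ acts trivially on $\C$, and the interval coordinate $H$ is the moment map up to a constant. We take $\cU$ so small that it misses $F_2\cup F_3$. It meets $F_1$ where the $\C^m$ coordinate vanishes.

Take $\phi$ from Proposition \ref{prop.family}. By Lemma \ref{lemma.multiple}(1) we may replace it by a multiple which is equivariantly null over the free $\Gamma$-space $S^1$. For $k\ge1$, represent $k\phi$ by a map $\C\to G_m'$ which is the identity outside a compact set. Let
\[
\psi=S(k\phi)\in G_{m+1}.
\]
Then $\psi$ commutes with $\Gamma$ and is the identity near $\C\times0$. The derivative of the map $\widetilde{k\phi}$ is block triangular. Therefore
\begin{equation}\label{eq.degree}
d\psi\text{, restricted to }\C\times(\text{a ray in }\C^m)\text{, represents }\pm k\nu(\phi)\in\pi_3U(m+1).
\end{equation}
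Suspending the null-homotopy as well, we get a $\Gamma$-equivariant family $\psi_{\theta,H}\in G_{m+1}$, for $(\theta,H)\in S^1\times[0,\epsilon)$. It equals $\psi$ for $H$ near $0$, and the identity for $H$ near $\epsilon$. Conjugate $\psi$ and this family by a small dilation, so that they are supported in $B$.

Now cut $M_0$ along $\cU\cap\{H=0\}$, and reglue by $(\theta,0^-,z)\sim(\theta,0^+,\psi(z))$. The result is a closed Hamiltonian circle manifold $M_k$. It agrees with $M_0$ outside a compact subset of $\cU\setminus X$.

\begin{lemma}\label{lemma.standard}
If the dilation is small enough, there is a symplectomorphism $M_0\to M_k$ which is the identity outside $\cU$.
\end{lemma}
\begin{proof}
Define a diffeomorphism by $(\theta,H,z)\mapsto(\theta,H,\psi_{\theta,H}(z))$ on $\cU\cap\{H\ge0\}$, and by the identity elsewhere. By Lemma \ref{lemma.suspension}, the segment from the form of $M_0$ to the pulled back form consists of symplectic forms. Their difference has compact support in $\cU$, and $H^2_c(\cU;\R)=0$. So Moser's argument applies inside $\cU$.
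\end{proof}

\subsection{A secondary Chern class}
Equivariant cohomology is taken with real coefficients. The set $F_j^*=F_j\setminus\cT$ is a copy of $\C\times\C^*$. The circle acts on it locally freely, with orbit space homeomorphic to $\R^3$. Therefore
\[
H^3_{S^1}(X,\cT)=\bigoplus_{j=1}^3H^3_c(F_j^*/S^1)=\R^3.
\]
This group surjects onto $H^3_{S^1}(X)$, since $H^3_{S^1}(\cT)=0$. Let $e\in H^3_{S^1}(X)$ be the image of a generator of the first summand.

\begin{lemma}\label{lemma.e}
The class $e$ is non-zero.
\end{lemma}
\begin{proof}
Otherwise some class in $H^2_{S^1}(\cT)$ would extend over $F_2$ and over $F_3$, but not over $F_1$. Restriction to the fixed points identifies $H^2_{S^1}(\cT)$ with the functions on $\{w_0,w_1,w_2,w_3\}$. A class extends over $F_j$ exactly when the function is affine on the three weights that belong to $F_j$. A function that is affine on $\{w_0,w_1,w_3\}$ and on $\{w_0,w_1,w_2\}$ is affine on all four weights.
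\end{proof}

Let $\kappa:M_k\to M_0$ be the identity outside $\cU\cap\{H\ge0\}$. On that set let it interpolate linearly, in the coordinate $z$, from $\psi^{-1}(z)$ near $H=0$ to $z$ near $H=\epsilon$. This is a smooth equivariant map, and it is the identity near $X$. Put $\cL_k=\kappa^*\mathcal O(1)$. The Euler sequence gives an equivariant isomorphism
\[
\kappa^*(TM_0\oplus\C)\cong E_k:=\bigoplus_{a=0}^n\cL_k\otimes\C_{w_a},
\]
where $\C_w$ is the character of weight $w$. Hence we have an isomorphism $\iota:TM_k\oplus\C\to E_k$ over $X$, and a difference class
\[
\ch_2[TM_k\oplus\C,\,E_k,\,\iota]\in H^4_{S^1}(M_k,X).
\]
The equivariant cohomology of $M_k$ is concentrated in even degrees, and injects into that of the fixed points \cite{Kirwan}. The two bundles are isomorphic at every fixed point. So the difference class is the coboundary of a unique class
\[
I_k\in H^3_{S^1}(X).
\]
For $k=0$ we take $\kappa$ to be the identity, and $I_0=0$.

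\begin{lemma}\label{lemma.value}
There is a constant $c\ne0$ such that $I_k=cke$ for all $k$.
\end{lemma}
\begin{proof}
Let $\cU_k\subset M_k$ be the reglued copy of $\cU$. The isomorphism $\iota$ extends over the complement of a compact subset of $\cU_k\setminus F_1$. So the difference class comes from $H^4_c((\cU_k\setminus F_1)/S^1)$. The space $\cU_k/S^1$ is a quotient $\R^{2n-1}/\Gamma$. Hence this group is generated by the coboundary of the generator of $H^3_c((\cU\cap F_1)/S^1)$, and $I_k$ is a multiple of $e$.

To find the multiple, work in the slice $\theta=0$. Let $R$ be the part of $\C\times(\text{a ray})$ that lies in $B$. Evaluate the class on the half-space
\[
\bigl((-\epsilon,0]\times R\bigr)\cup\bigl([0,\epsilon)\times\psi(R)\bigr),
\]
whose boundary is the slice of $F_1$. There $\kappa^*TM_0$ is trivialized by the product coordinates. The bundle $TM_k$ is trivialized in the same way on each of the two pieces, with transition function $d\psi|_R$. These trivializations correspond under $\iota$. By \eqref{eq.degree} the value is $k\nu(\phi)$, up to a sign independent of $k$.
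\end{proof}

The second main step, also proved in Section \ref{section.main}, is that $I_k$ is an invariant of the action.

\begin{proposition}\label{prop.invariant}
If there is an equivariant symplectomorphism $M_k\to M_l$, then $I_k=I_l$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm.circle}]
Let $\alpha_k$ be the action on $M_k$, transported to $\CP^n$ by Lemma \ref{lemma.standard}. Then (1) holds. Statement (2) follows from Lemmas \ref{lemma.e} and \ref{lemma.value} and Proposition \ref{prop.invariant}. Suppose a linear action is conjugate to $\alpha_k$. Then it has isolated fixed points, and its moment map takes the same values at them as that of $\alpha_0$, up to a constant. These values determine the weights of a linear action up to order and a common shift. So that action is conjugate to $\alpha_0$, and $k=0$ by (2).
\end{proof}

\section{Main arguments}\label{section.main}
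We begin with the input from smooth topology. Let $V$ be $\C^3$, with $\Z/7$ acting with weights $1,2,4$.

\begin{lemma}\label{lemma.lens}
There is a based loop $f_s$ of equivariant diffeomorphisms of $V$, supported in the open unit ball, such that near the origin $f_s$ is multiplication by $y_s\in U(1)$, where the loop $y_s$ has degree $N\ne0$.
\end{lemma}
\begin{proof}
Let $L=S^5/(\Z/7)$, and let $y$ be the loop of diffeomorphisms of $L$ given by multiplication by unit scalars. We first show that $y$ has finite order in $\pi_1\widetilde\Diff(L)$, where $\widetilde\Diff$ denotes the block diffeomorphism group. For the surgery theory see \cite{Wall,WW}.

Every group $H^i(L;\pi_{i+1}L)$ is finite, so the space $\mathrm{hAut}(L)$ of homotopy self-equivalences has finite fundamental group. Hence a non-zero multiple of $y$ lifts to $\pi_2(\mathrm{hAut}(L)/\widetilde\Diff(L))$. This is the smooth simple structure group $\mathcal S_\partial(L\times D^2)$. In the exact sequence
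\[
L_8^s(\Z[\Z/7])\to\mathcal S_\partial(L\times D^2)\to[(L\times D^2)/\partial,\,G/O]
\]
the last group is finite, because $(L\times D^2)/\partial$ has reduced rational cohomology only in degrees $2$ and $7$. So for some $N\ge1$ the class $Ny$ is the image of an element $\lambda\in L_8^s(\Z[\Z/7])$.

It follows that the $L$-bundle over $S^2$ with clutching loop $Ny$ is cobordant to $L\times S^2$, by an $8$-manifold with fundamental group $\Z/7$ whose multisignature is that of $\lambda$. The universal cover of the cobordism is bounded by the sphere bundles of $\mathcal O(\pm N)^{\oplus3}$ and $\mathcal O^{\oplus3}$ over $S^2$. Attach the two disc bundles. They have no middle dimensional cohomology, so the equivariant signature is unchanged. We obtain a closed $\Z/7$-manifold whose fixed set consists of two $2$-spheres.

Let $g\ne1$ rotate the normal lines through the angles $\theta,2\theta,4\theta$. In the $G$-signature theorem \cite{AS}, the sphere with trivial normal bundle contributes zero. The other sphere contributes a constant times
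\[
N\cot\tfrac\theta2\,\cot\theta\,\cot2\theta\,\bigl(\csc\theta+\csc2\theta+\csc4\theta\bigr).
\]
This vanishes by \eqref{eq.ewing}. To check that identity, sum $\csc2a=\cot a-\cot2a$ over $a=\theta,2\theta,4\theta$, and use $8\theta\equiv\theta$ modulo $2\pi$.

Thus the multisignature of $\lambda$ is a multiple of the regular representation. The multisignature has finite kernel \cite[Chapter 13A]{Wall}, so a non-zero multiple of $\lambda$ comes from $L_8(\Z)$. That group acts on the structure group through the finite group $bP_8$. So $y$ has finite order in $\pi_1\widetilde\Diff(L)$, as claimed.

This means that the twist $(x,\rho)\mapsto(e^{2\pi iN\rho}x,\rho)$ of $L\times[0,1]$ is pseudoisotopic to the identity relative to the boundary, for some $N\ge1$. The group $\pi_0\mathcal C(L\times[0,1])$ is finite. After replacing $N$ by a multiple, the twist is therefore isotopic to the identity relative to the boundary.

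Finally let $\chi(\rho)$ equal $1$ for $\rho\le1/3$ and $0$ for $\rho\ge2/3$. The path $v\mapsto e^{2\pi iNs\chi(|v|)}v$, $0\le s\le1$, starts at the identity of $V$. It ends at a lift of the twist, or of its inverse, to the shell $1/3\le|v|\le2/3$. Continue it by the lift of an isotopy to the identity. This gives the required loop.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.family}]
\emph{Step 1: a class in $\pi_2G_6'$ with $\nu\ne0$.} Regard $V$ as a real Euclidean representation, and identify $T^*V=V\times V$ with $V\otimes_\R\C$. Its complex weights are $\pm1,\pm2,\pm4$, so it is our $\C^6$. Define equivariant symplectomorphisms
\[
A_s(q,p)=\bigl(f_s(q),\,df_s(q)^{-T}p\bigr),\qquad B_t(q,p)=\bigl(df_t(p)^{-T}q,\,f_t(p)\bigr),
\]
and put
\[
\phi_{s,t}=A_sB_tA_s^{-1}B_t^{-1}.
\]
Let $C\ge1$ bound the norms of all $df_s$ and their inverses. If $|q|>C$, then both $(q,p)$ and $B_t^{-1}(q,p)$ lie in the set $\{|q|>1\}$, on which $A_s$ is the identity. So $\phi_{s,t}$ fixes $(q,p)$. Similarly it fixes $(q,p)$ if $|p|>C$. Thus $\phi_{s,t}$ has compact support. Near the origin $A_s$ and $B_t$ are commuting linear maps, so $\phi_{s,t}$ is the identity there. It is also the identity if $s=0$ or $t=0$. We obtain $\phi\in\pi_2G_6'$.

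We compute $\nu(\phi)$ along a ray $(\rho q_0,0)$, where $|q_0|=1$ and $0\le\rho\le C+1$. Near the zero section, $B_t$ is the cotangent lift of the orthogonal map $y_t$. So there $\phi_{s,t}$ is the cotangent lift of $f_sy_tf_s^{-1}y_t^{-1}$. Its derivative at $(\rho q_0,0)$ is $D\oplus D^{-T}$, where
\[
D=df_s(x_1)\,y_t\,df_s(x_2)^{-1}\,y_t^{-1},\qquad x_2=f_s^{-1}(y_t^{-1}\rho q_0),\quad x_1=y_tx_2.
\]
Hence $\nu(\phi)$ is the degree of $D$ on $T^2\times[0,C+1]$, where we retract $GL_6(\R)$ to $O(6)\subset U(6)$.

The maps $x_i$ vanish at $\rho=0$, and satisfy $|x_i|\ge1$ at $\rho=C+1$. These two conditions force $D=1$ at both ends. Since $\{|x|\ge1\}\simeq S^5$ is $4$-connected, both $x_i$ can be deformed to $\rho q_0$ through maps satisfying them. So we may replace $D$ by
\[
a_{s,\rho}\,y_t\,a_{s,\rho}^{-1}\,y_t^{-1},
\]
where $a_{s,\rho}\in SO(6)$ is the orthogonal part of $df_s(\rho q_0)$. Here $a_{s,0}=y_s$, and $a=1$ on the other three sides of the $(s,\rho)$ rectangle.

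On $V\otimes_\R\C$ we have $y_t=zP+z^{-1}(1-P)$, where $P$ is a projection of rank $3$ and $z$ goes $N$ times around the unit circle. The projections $aPa^{-1}$ equal $P$ on the boundary of the rectangle. So their images form a bundle $E$ over $S^2$. Its clutching function is the restriction of $y_s$ to the image of $P$, whence $c_1(E)=\pm3N$ and $c_1(E^\perp)=\mp3N$. By \eqref{eq.bott}, the degree of $ay_ta^{-1}$ on $S^2\times S^1$ is
\[
\pm\bigl(Nc_1(E)-Nc_1(E^\perp)\bigr)=\pm6N^2.
\]
The factor $y_t^{-1}$ has degree zero. Thus $\nu(\phi)=\pm6N^2\ne0$.

\emph{Step 2: removing the underlying class.} Let $\phi\in\pi_2G_m'$ be arbitrary. Choose a small ball in $\C^m$ whose $\Gamma$-translates are disjoint from each other and from a closed ray. Conjugating by a dilation and a translation, we get a family $\phi_0$ supported in this ball and homotopic to $\phi$ in $G_m$. The families $\gamma\phi_0\gamma^{-1}$, $\gamma\in\Gamma$, commute. Their product $\phi_1$ therefore lies in $G_m'$, and $\nu(\phi_1)=0$. Since $U(m)$ is connected, $\phi_1=|\Gamma|\phi$ in $\pi_2G_m$. So $|\Gamma|\phi-\phi_1$ maps to zero in $\pi_2G_m$, and its invariant is $|\Gamma|\nu(\phi)$. With Step 1 this proves the case $m=6$.

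\emph{Step 3: raising the dimension.} Let $m>6$ and write $\C^m=W\oplus\C^6$. The group $\Gamma$ acts on $\C^6$ through $\Z/7$, and acts freely on the unit sphere $S(W)$. Let $\phi\in\pi_2G_6'$ be the class just obtained. By Lemma \ref{lemma.multiple}(1), after passing to a multiple it is equivariantly null over $S(W)$.

Use $|w|$ as the parameter of this null-homotopy. We get a based $S^2$-family of equivariant maps $\Phi:W\to G_6$, with $\Phi_w=\phi$ for $w$ near $0$, and $\Phi_w$ the identity for $|w|\ge1$. By Lemma \ref{lemma.suspension}, $S\Phi$ is a class in $\pi_2G_m'$, and $\nu(S\Phi)=\nu(\widetilde\Phi)$. Computing along a ray in $0\times\C^6$ gives $\nu(\widetilde\Phi)=\nu(\phi)\ne0$. Now apply Step 2 again.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.invariant}]
Let $h:M_k\to M_l$ be an equivariant symplectomorphism. It preserves the moment map up to a constant, so it fixes each $p_a$. Hence it preserves each $F_j$, and each of the three spheres in $\cT$, which are the intersections of pairs of these planes. Recall that $M_k$ and $M_l$ are both identified with $M_0$ near $X$.

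\emph{Step 1: normalization.} After an equivariant Hamiltonian isotopy, we may assume that $h$ is the identity near $\cT$. Near $p_0$ this follows from the Alexander trick, since the centralizer of the circle in the linear symplectic group is connected.

On each sphere of $\cT$, the map $h$ rotates every orbit. Its derivative along the sphere is described by a path which is parametrized by the interval of orbits, and starts at the identity at $p_0$. The normal weights of the stabilizer are distinct. So the group in which this path lies retracts to the diagonal torus of rank $n$, both in the interior of the interval and at its far end. We may therefore contract the path to its starting point. The resulting isotopy of $1$-jets is generated by invariant Hamiltonians which vanish near $p_0$. Once the $1$-jet is trivial, the equivariant Moser argument makes $h$ the identity near the sphere.

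The line bundles $\cL_k$ and $h^*\cL_l$ have the same weights at the fixed points. So they have the same class in $H^2_{S^1}(M_k;\Z)\cong\Z^2$, and are equivariantly isomorphic \cite{HY}. Since $\cT/S^1$ is a tree, we can choose the isomorphism to be the identity near $\cT$. It induces $b:E_k\to E_l$, covering $h$.

Let $\mathcal E=(TM_0\oplus\C)|_X$, and use $\iota$ to view both $dh\oplus1$ and $b$ as automorphisms of $\mathcal E$ covering $h|_X$. We deform $dh$ to a unitary map, without changing it near $\cT$. Then
\[
u=b^{-1}\circ(dh\oplus1)
\]
is an automorphism of $\mathcal E$ which covers the identity, and is the identity near $\cT$. Under the global isomorphisms $dh\oplus1$ and $b$, the pullback of the difference class of $M_l$ becomes the difference class of $M_k$, with $\iota$ replaced by $\iota u$. Therefore $h^*I_l-I_k$ is, up to sign, the image of the Chern--Simons class of $u$ in $H^3_{S^1}(X,\cT)$. The map $h$ has degree one on each $F_j^*/S^1$, so $h^*I_l=I_l$. It remains to show that the Chern--Simons class of $u$ vanishes on each $F^*=F_j^*$.

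\emph{Step 2: a homomorphism.} Consider the equivariant unitary automorphisms $v$ of $\mathcal E|_{F^*}$ which cover a diffeomorphism $\bar v$ of $F^*$, and are the identity near $\cT$. The action on $F^*$ is locally free, so there is an invariant unitary connection $\nabla$ whose derivative along the orbits is the Lie derivative. The transgression form $CS(\nabla,v^*\nabla)$ of $\ch_2$ is then basic and compactly supported. Put
\[
\sigma(v)=\int_{F^*/S^1}CS(\nabla,v^*\nabla).
\]
Changing $\nabla$ to $\nabla'$ changes the integrand by $\bar v^*\tau-\tau$, where $\tau=CS(\nabla,\nabla')$, plus the differential of a compactly supported basic form. Both terms integrate to zero. So $\sigma$ is independent of $\nabla$. By the cocycle property of transgression forms it is a homomorphism. The number we need is $\sigma(u)$.

We claim that $\sigma(v)=0$ whenever $v$ preserves each summand of a splitting of $\mathcal E|_{F^*}$ into equivariant line bundles. Choose $\nabla$ compatible with the splitting. It is then enough to treat one line bundle. The basic cohomology of $F^*$ is that of $\R^3$, so $H^2=0$ and $H^1_c=0$. Up to a constant factor, the curvature is thus $d\beta$ for a basic $1$-form $\beta$, and
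\[
v^*\nabla-\nabla=\bar v^*\beta-\beta+df
\]
for a compactly supported invariant function $f$. The transgression form is a constant times
\[
(\bar v^*\beta-\beta+df)\wedge(d\beta+\bar v^*d\beta).
\]
This equals $\bar v^*(\beta\wedge d\beta)-\beta\wedge d\beta$ plus the differential of a compactly supported basic form. Its integral vanishes, which proves the claim.

\emph{Step 3: the two splittings.} The map $b$ preserves the splitting $\bigoplus_a\mathcal O(1)\otimes\C_{w_a}$. So $\sigma(b)=0$.

For $dh$ we use a different splitting. An invariant compatible complex structure $J$ on $TM_0|_{F^*}$ splits this bundle into equivariant lines. These are the complex span of the vector field generating the action, its orthogonal complement in $TF^*$, and the eigenspaces of $\Z/g_j$ in the normal bundle. The eigenspaces are lines because the normal weights are distinct. The map $dh$ carries the splitting of $J$ to that of $h_*J$. Join $h_*J$ to $J$ by a path of invariant compatible structures which is constant near $\cT$. This gives a homotopy from $dh$ to a unitary map which preserves the splitting of $J$. So $\sigma(dh\oplus1)=0$, and hence $\sigma(u)=0$.
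\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.infinite}]
Write $\cG=\Ham(\CP^n)$ and $K=PU(n+1)$. Let $\Gamma\subset K$ act on $\CP^n=\mathbb P(\C\oplus\C^n)$ through our representation on $\C^n$. The $n+1$ weights are distinct, so the identity component of $K^\Gamma$ is a maximal torus. By Theorem \ref{thm.sullivan},
\begin{equation}\label{eq.aspherical}
\pi_2\widehat K^{h\Gamma}=\pi_3\widehat K^{h\Gamma}=0.
\end{equation}

The group $K$ acts simply transitively on the unitary frames of $\CP^n$. So for $g\in\cG$ and $x\in\CP^n$ there is a unique $\Theta_g(x)\in K$ which sends $x$ to $g(x)$, and whose derivative at $x$ is the unitary part of $dg_x$. Let $x_\rho$, $0\le\rho\le1$, be the real segment from $[1:0:\cdots:0]$ to $[0:1:0:\cdots:0]$. Put $\theta_\rho(g)=\Theta_g(x_\rho)$. The end points of the segment are fixed by $\Gamma$. So $\theta_0,\theta_1:\cG\to K$ are equivariant, and $\theta_\rho$ is a non-equivariant homotopy between them. We obtain a map from $\widehat\cG^{h\Gamma}$ to the homotopy pullback of
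\[
\widehat K^{h\Gamma}\to\widehat K\leftarrow\widehat K^{h\Gamma}.
\]
By \eqref{eq.aspherical}, the second homotopy group of this pullback is $\pi_3\widehat K$, the group $\Z_7$ of $7$-adic integers. So we have a homomorphism
\[
\mu:\pi_2(\widehat\cG^{h\Gamma})\to\Z_7.
\]

Take $\phi$ from Proposition \ref{prop.family}, with $m=n$. Conjugate it, together with its null-homotopy, by a small dilation. We may then transplant both to the standard $U(n)$-invariant Darboux ball centered at $x_0$, and regard $\phi$ as a sphere in $\cG^\Gamma$. We have $\theta_0(\phi)=\theta_1(\phi)=1$. So $\mu(\phi)$ is the class of $\theta_\rho(\phi)$ in $\pi_3K$. As the dilation factor tends to zero, this map converges, after reparametrizing the segment, to the unitary part of $d\phi$ along a ray. The inclusion $U(n)\subset K$ is an isomorphism on $\pi_3$. Thus $\mu(\phi)=\pm\nu(\phi)\ne0$, and
\begin{equation}\label{eq.order}
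\phi\text{ has infinite order in }\pi_2(\widehat\cG^{h\Gamma}).
\end{equation}
By Theorem \ref{thm.dw} this proves (2).

For (1), let $\mathcal H=\theta_1^{-1}(1)$. Since $\theta_1(ag)=a\theta_1(g)$ for $a\in K$, multiplication is a homeomorphism $K\times\mathcal H\to\cG$. So the cokernel in (1) is $\pi_j\mathcal H$. The sphere $\phi$ lies in $\mathcal H^\Gamma$, and its null-homotopy lies in $\mathcal H$. If $\pi_j\mathcal H$ vanished for all large $j$, then by Lemma \ref{lemma.multiple}(2) a non-zero multiple of $\phi$ would vanish in $\pi_2(\mathcal H^{h\Gamma})$. This contradicts \eqref{eq.order}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.hofer}]
Regard the sphere $\phi$ of the previous proof as a loop of based loops. These loops are generated by Hamiltonians supported in the Darboux ball. Conjugation by a dilation of factor $\lambda$ multiplies their oscillation by $\lambda^2$. So for small $\lambda$ every loop in the family has Hofer length at most $E$, and in particular has $L^+\le E$.

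Let $S$ be the path component of the constant loop in $\Omega^E\cG$. It is invariant under conjugation by $\Gamma$, and $\phi$ is a loop in $S^\Gamma$. Suppose that $S$ is $\F_7$-acyclic. The space $\Omega\widehat\cG$ is local for $\F_7$-homology, so the space of based maps from $S$ to $\Omega\widehat\cG$ is weakly contractible. Then its homotopy fixed point space is weakly contractible too. Hence the equivariant map $S\to\Omega\widehat\cG$ becomes equivariantly null-homotopic after taking the product of $S$ with $E\Gamma$. It follows that $\phi$ vanishes in
\[
\pi_1\bigl((\Omega\widehat\cG)^{h\Gamma}\bigr)=\pi_2(\widehat\cG^{h\Gamma}),
\]
contrary to \eqref{eq.order}.

The Hofer ball of radius $E$ is also invariant under conjugation, and it contains the sphere $\phi$. The same argument applies to the path component of the identity in this ball, with $\widehat\cG$ in place of $\Omega\widehat\cG$.
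\end{proof}

\end{document}
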